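\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Blow-up for the non-integrable Ishimori system]{Stable blow-up and growth of the critical Sobolev norm for the non-integrable hyperbolic-elliptic Ishimori system}
\author{Claude}
\date{Autonomous unpublished manuscript}

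\begin{abstract}
We study large solutions of the hyperbolic-elliptic Ishimori system with coupling constant $\kappa$, without symmetry assumptions. For $\kappa$ slightly above the integrable value $1$, an open set of smooth data blows up in finite time at the self-similar rate. This set meets every homotopy class and is dense in $H^\varsigma$ for $\varsigma<1$. For $\kappa$ slightly below $1$, an open set of degree one data gives global solutions which spread like $\sqrt t$. In both cases the energy diverges logarithmically. We also prove a non-perturbative result: for $\kappa\le0$, every solution of nonzero degree blows up in finite time or is unbounded in $H^1$. For the hyperbolic Schr\"odinger map ($\kappa=0$) the growth takes place in the critical norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about large solutions of the hyperbolic-elliptic Ishimori system \cite{Ish}
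\begin{equation}\label{ish}
\begin{cases}
\pa_tS=S\times\Box S+\kappa(\pa_1\phi\,\pa_2S+\pa_2\phi\,\pa_1S),&\Box=\pa_1^2-\pa_2^2,\\
\Delta\phi=2\omega,&\omega=S\cdot(\pa_1S\times\pa_2S),\\
S|_{t=0}=S_0.
\end{cases}
\end{equation}
The unknown $S$ maps $\R^2$ to $\mathbb S^2$, and $\nabla\phi=2\nabla\Delta^{-1}\omega$, where $\nabla\Delta^{-1}$ is convolution with $x/(2\pi|x|^2)$. The degree and the energy are
\[
\deg S=\frac1{4\pi}\int\omega,\qquad E(t)=\int|\nabla S|^2\ge8\pi|\deg S|.
\]
The energy is invariant under the scaling $S(\lambda^2t,\lambda x)$, so $\dot H^1$ is the critical space. For $\kappa=1$ the system is integrable and $E$ is conserved. For other $\kappa$ the energy is not conserved. The case $\kappa=0$ is the hyperbolic Schr\"odinger map.

The local theory is due to Soyeur \cite{Soy}, Kenig and Nahmod \cite{KN}, and Wang \cite{Wang}. Small energy global well-posedness was obtained for $\kappa=1$ by Bejenaru, Ionescu and Kenig \cite{BIK}. Zhang and Zhou \cite{ZZ} treated general $\kappa$, using the caloric gauge of \cite{BIKT}, and obtained uniform bounds for all Sobolev norms.\footnote{We write the coupling term with mixed indices, as in \cite{BIK,Wang}. In \cite{ZZ} it is printed with equal indices. The two forms agree for $\kappa=0$, and our proofs use no result of \cite{ZZ}.} This leaves the question of what happens when the energy is not small.

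For $\kappa=1$ the system is gauge equivalent to focusing Davey--Stewartson II equations. These have Ozawa's explicit singular solution \cite{Oz}, and their lump solitons are structurally unstable \cite{GK}. The numerical work \cite{KS} suggests that blow-up does not survive in non-integrable Davey--Stewartson II type systems. For the elliptic Schr\"odinger map, equivariant solutions that concentrate faster than the self-similar rate were constructed in \cite{MRR,Per}. To our knowledge, for \eqref{ish} with $\kappa\ne1$ neither blow-up nor unbounded growth of the energy was known.

We show that both occur, and that $\kappa=1$ separates collapse from spreading. Fix $Q\in\mathbb S^2$, and let $H^\infty_Q$ be the set of maps $S:\R^2\to\mathbb S^2$ with $S-Q\in H^j$ for all $j$.

\begin{theorem}\label{thmA}
There is $\eta_0>0$ such that the following holds when $0<\eta:=|\kappa-1|<\eta_0$.

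{\rm(a)} If $\kappa>1$, there is an open set $\mathcal O\subset H^\infty_Q$ of data whose solutions have finite lifespan $T$. It contains maps of every degree, and degree one maps with energy arbitrarily close to $8\pi$. It is dense in $H^\infty_Q$ for the $H^\varsigma$ distance, for every $0\le\varsigma<1$.

{\rm(b)} If $\kappa<1$, there is a nonempty set $\mathcal O$ of degree one data with $S_0-Q$ Schwartz, open in the Schwartz topology, whose solutions have lifespan $T=\infty$.

{\rm(c)} In both cases, for $S_0\in\mathcal O$ there are $\lambda(t)>0$ and $z(t)\in\R^2$ such that, for $0\le t<T$,
\begin{gather}
\sup_y\Big|\lambda^2|\nabla S|^2(t,z+\lambda y)-\frac8{(1+|y|^2)^2}\Big|\le\eta^{9/10},\label{profile}\\
\lambda(t)^2=\big(1+O(\eta^{1/10})\big)\cdot
\begin{cases}4\eta(T-t),&\kappa>1,\\ \lambda(0)^2+4\eta t,&\kappa<1.\end{cases}\label{rate}
\end{gather}
For $t$ close enough to $T$,
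\begin{equation}\label{growth}
E(t)=16\pi\eta\Big(\log\frac1\eta+O(1)\Big)|\log\lambda(t)|.
\end{equation}
The implicit constants are absolute.
\end{theorem}

In particular $\|\nabla S(t)\|_\infty\sim(T-t)^{-1/2}$ in case (a). The closest precedent is the stable self-similar blow-up of Merle, Rapha\"el and Szeftel \cite{MRS} for the slightly mass supercritical NLS. Here the scaling does not depend on $\kappa$, and the collapse is driven by the loss of energy conservation.

The second theorem applies to all topologically nontrivial data.

\begin{theorem}\label{thmB}
Let $S\in C([0,T];H^\infty_Q)$ be a solution of \eqref{ish} of nonzero degree, with $\|\nabla S(t)\|_2^2\le E$ and $\|S(t)-Q\|_2^2\le M$ on $[0,T]$.

{\rm(a)} If $\kappa\le0$, then $T\le M\exp(C_\kappa E^3)$.

{\rm(b)} If $\kappa>0$ and $E<8\pi\kappa\lceil1/\kappa\rceil^2$, then $T\le C(\kappa,E)M$.

Consequently, for $\kappa\le0$ every solution of nonzero degree either blows up in finite time or satisfies $\sup_{t\le T}\|S(t)-Q\|_{H^1}^2\gtrsim_\kappa(\log T)^{1/3}$ for large $T$. For $\kappa=0$ one may replace $H^1$ by $\dot H^1$.
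\end{theorem}

The threshold in (b) exceeds $8\pi$ exactly when $\kappa\ne1$. Theorem \ref{thmA} is perturbative in $\kappa-1$, and Theorem \ref{thmB} does not decide between its two alternatives. Finite time blow-up for $\kappa=0$ remains open.

\subsection{The modified spin model in Coulomb gauge}
We identify $\R^2$ with $\mathbb C$ and write
\[
\pa=\tfrac12(\pa_1-i\pa_2),\quad\pb=\tfrac12(\pa_1+i\pa_2),\quad\cR=\Box\Delta^{-1},\quad[x]=x_1^2-x_2^2,\quad\delta=\kappa-1.
\]
As in \cite{BIK}, choose a smooth unit field $e\perp S$ and set, for $\alpha=t,1,2$,
\[
\psi_\alpha=e\cdot\pa_\alpha S+i(S\times e)\cdot\pa_\alpha S,\qquad A_\alpha=(S\times e)\cdot\pa_\alpha e,\qquad D_\alpha=\pa_\alpha+iA_\alpha .
\]
Then $D_\alpha\psi_\beta=D_\beta\psi_\alpha$ and $\pa_\alpha A_\beta-\pa_\beta A_\alpha=\Im(\psi_\alpha\overline{\psi_\beta})$. Put $h=\phi/2$. Since $\pa_1A_2-\pa_2A_1=-\omega$, we can rotate $e$ so that $(A_1,A_2)=(\pa_2h,-\pa_1h)$. No condition is imposed on $e$ at infinity. Define
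\[
p=\tfrac12(\psi_1-i\psi_2),\quad q=\tfrac12(\psi_1+i\psi_2),\quad D=\pa-\pa h,\quad\bar D=\pb+\pb h .
\]
For a solution in $C(I;H_Q^\infty)$ we have $p,q\in C(I;H^\infty)$, and
\begin{equation}\label{constr}
\bar Dp=Dq,\qquad\Delta h=\omega=|p|^2-|q|^2,\qquad|\nabla S|^2=2|p|^2+2|q|^2.
\end{equation}
In particular $E=8\pi\deg S+4\|q\|_2^2$.

\begin{proposition}
After a rotation of $e$ depending only on $t$,
\begin{equation}\label{pq}
\begin{aligned}
\pa_tq&=i\Box q+2i(\cR|q|^2)q+\delta(\cT_+q+i\omega p),\\
\pa_tp&=i\Box p+2i(\cR|p|^2)p+\delta(\cT_-p-i\omega q).
\end{aligned}
\end{equation}
Here $\cT_\pm=b\cdot\nabla+\frac12\operatorname{div}b-i([\nabla h]\pm\Box h)$ is skew-adjoint, and $b=2(\pa_2h,\pa_1h)$. Moreover
\begin{equation}\label{charge}
\pa_t\omega=\pa_1\pa_2|\nabla S|^2-\Delta(\pa_1S\cdot\pa_2S)+\kappa\operatorname{div}(\omega b).
\end{equation}
\end{proposition}

\begin{proof}
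Equation \eqref{ish} reads $\psi_t=2iB$, where $B=Dp+\bar Dq+2\kappa(p\,\pa h-q\,\pb h)$. The curvature identity and \eqref{constr} give
\[
\pa(i\pa_th-A_t)=B\bar q+\bar Bp=\pa(p\bar q-\bar pq)+\pb(|p|^2+|q|^2)+2\kappa\omega\,\pb h=\pa\Xi,
\]
where $\Xi=2i\Im(p\bar q)+4\pb^2h+8\pb^2\Delta^{-1}|q|^2+4\kappa(\pb h)^2$. Thus $i\pa_th-A_t-\Xi$ is antiholomorphic. Its imaginary part has gradient in $L^4$, so it is constant in $x$. After a rotation depending on $t$,
\[
-A_t=\Re\Xi=\Box h+2\cR|q|^2+\kappa[\nabla h],\qquad\pa_t\omega=\Delta\Im\Xi .
\]
The second identity is \eqref{charge}, since $2\Im(p\bar q)=-\pa_1S\cdot\pa_2S$ and $2\Delta(\pa_1h\,\pa_2h)=\operatorname{div}(\omega b)$. Next, $D\bar D-\bar DD=\omega/2$, so
\begin{align*}
D_tq=2i\bar DB&=2i\big(D^2+\bar D^2+2\kappa(\pa h\,D-\pb h\,\bar D-\pb^2h)\big)q+i\delta\omega p,\\
D_tp=2iDB&=2i\big(D^2+\bar D^2+2\kappa(\pa h\,D-\pb h\,\bar D+\pa^2h)\big)p-i\delta\omega q.
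\end{align*}
Expanding and inserting $A_t$ gives \eqref{pq}.
\end{proof}

The degree one harmonic map corresponds to
\[
q=0,\qquad p=W:=\frac2{1+|x|^2},\qquad h=h_0:=\log(1+|x|^2).
\]
We have $\Delta h_0=W^2$ and $\Box W+2(\Box h_0)W=0$, so this is a static solution of \eqref{pq} when $\delta=0$.

\subsection{Outline of the proof}
As in the work of Gustafson, Nakanishi and Tsai \cite{GNT}, we use the field $q$, which vanishes on the harmonic map, as the dispersive unknown. To leading order it is a free wave with source $i\delta W^3$. The constraint in \eqref{constr} transmits this wave to $p$. An exact intertwining identity (Lemma \ref{inter}) computes its effect on the scale, and the result is $\frac d{dt}\lambda^2\approx-4\delta$. The radiation has unbounded energy, but it stays small in rescaled norms of positive order.

Throughout, $\eta=|\delta|$ is small and
\[
\ep=10^{-3},\qquad k=r=1000,\qquad 1/r'=1-\ep,\qquad\langle f,g\rangle=\Re\int f\bar g.
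\]
Let $\Lambda=1+y\cdot\nabla$ and $(Y_0,Y_1,Y_2,Y_3)=(\Lambda W,\pa_1W,\pa_2W,iW)$. Let $Z_j$ be a real multiple of $Y_j$ times a radial $C_c^\infty$ cutoff, normalized so that $\langle Y_i,Z_j\rangle=\delta_{ij}$. We decompose
\begin{equation}\label{dec}
p=\frac{e^{i\alpha}}\lambda(W+v)(s,y),\quad q=\frac{e^{i\alpha}}\lambda u(s,y),\quad y=\frac{x-z}\lambda,\quad s=\int_0^t\frac{dt'}{\lambda^2},\quad\langle v,Z_j\rangle=0.
\end{equation}
By the implicit function theorem, the last conditions determine $C^1$ functions $(\lambda,z,\alpha)$ as long as $\|v\|_r$ is small. By scaling and translation we assume $\lambda(0)=1$ and $z(0)=0$. Set
\[
a=\lambda_s/\lambda,\qquad\beta=z_s/\lambda,\qquad\gamma=\alpha_s .
\]
When the bubble spreads, earlier radiation oscillates rapidly at the current scale. We remove this oscillation by a quadratic phase. Let
\begin{gather*}
c=0\ \text{ if }\delta>0,\qquad c=\frac{\lambda^2}{t+1/(4\eta)}\ \text{ if }\delta<0,\qquad\Theta=\frac c4\big([y+z/\lambda]-[z/\lambda]\big),\\
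w=(\tilde u,\tilde v):=\big(e^{-i\Theta}u,\ e^{-i\Theta}(W+v)-W\big).
\end{gather*}
For $\delta>0$ this is simply $w=(u,v)$.

\begin{definition}
A datum $S_0\in H_Q^\infty$ is \emph{admissible} if, after a translation and a dilation, it has a decomposition \eqref{dec} with $\lambda=1$, $z=0$ and
\begin{equation}\label{adm}
\|(u,v)\|_{\dot H^{1-2\ep}}<\eta^{1.9},\qquad\|w\|_{\dot H^{\ep/2}\cap\dot H^k}<\eta^{0.495}.
\end{equation}
If $\delta<0$ we also require that $S_0-Q$ be Schwartz and that $\|u\|_{r'}<1$.
\end{definition}

For an admissible datum, the bootstrap assumptions on an interval $[0,s_0]$ are
\begin{gather}
\|w\|_r\le\eta^{0.99},\qquad\|w\|_{\dot H^{\ep/2}}\le\eta^{0.49},\qquad\|w\|_{\dot H^k}\le\eta^{-0.1},\label{B1}\\
|\beta|+|\gamma|\le\eta^{1-\ep},\qquad|a+2\delta|\le\eta/10+\eta^{1-\ep}\langle s\rangle^{-1/2}.\label{B2}
\end{gather}

\begin{proposition}[Modulation bootstrap]\label{propM}
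The inequalities \eqref{B1} and \eqref{B2} are strict at $s=0$. If they hold on $[0,s_0]$, then on that interval
\begin{gather}
\|w\|_r\lesssim\eta^{1-2\ep},\qquad|a|+|\beta|+|\gamma|\lesssim\eta,\qquad|a+2\delta|\lesssim\eta^{1.1}+\eta\langle s\rangle^{-1/2},\label{impM}\\
\frac{dE}{ds}=32\pi\eta^2\Big(\log\frac1\eta+O(1)\Big)\quad\text{for }s\ge1/\eta.\label{dE}
\end{gather}
\end{proposition}

\begin{proposition}[Radiation bootstrap]\label{propR}
If \eqref{B1} and \eqref{B2} hold on $[0,s_0]$, then on that interval
\[
\|w\|_{\dot H^{\ep/2}}\lesssim\eta^{0.495},\qquad\|w\|_{\dot H^k}\lesssim\eta^{-0.1+\ep/4}.
\]
\end{proposition}

These are proved in Sections \ref{secM} and \ref{secR}. The proof of Theorem \ref{thmB}, in Section \ref{secB}, is independent of them.

\begin{proof}[Proof of Theorem \ref{thmA}]
\textbf{(i) Dynamics of admissible data.} By continuity and the two propositions, the bootstrap bounds hold on the whole lifespan. Lemma \ref{static} below then gives \eqref{profile} and $\|\nabla S\|_\infty^2+\|\nabla^2\phi\|_\infty\lesssim\lambda^{-2}$. If $s$ stayed bounded, $\lambda$ would stay between two positive constants and $T$ would be finite, contradicting Lemma \ref{lwp}. So $s\to\infty$.

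For $s\le\eta^{-1/4}$ we have $\lambda=1+O(\eta^{3/4})$. For larger $s$, \eqref{impM} gives
\[
\frac d{dt}\lambda^2=2\frac d{ds}\log\lambda=2a=-4\delta\big(1+O(\eta^{0.1})\big).
\]
Hence $T=\int_0^\infty\lambda^2ds$ is finite if $\delta>0$ and infinite if $\delta<0$, and \eqref{rate} follows. Integrating \eqref{dE} gives \eqref{growth}.

\textbf{(ii) Admissibility is open.} Fix $e$ at the origin. The frame solves a linear ODE along rays, with coefficients given by $S$, $\nabla S$ and $\nabla h$. So it depends continuously on $S$, locally uniformly. By dominated convergence, $(p,q)$ depends continuously on $S$ in $H^\infty$, and also in the Schwartz topology. The parameters in \eqref{dec} are continuous in $p$. Hence admissibility is an open condition.

\textbf{(iii) Existence of admissible data.} Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\Sigma_R$ be the map given by $\chi(|x|/R)/(x_1+ix_2)$ in a stereographic coordinate vanishing at $Q$, oriented so that the degree is one. Its density $\omega$ is radial and equals $W^2$ on $B_R$, so $\nabla h=\nabla h_0$ there. On $B_R$ we have $q=0$, and $p/W$ is holomorphic of modulus one. We may thus take $p=W$ on $B_R$. The fields vanish outside $B_{2R}$, and
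\[
|\nabla^j(p-W,q)|\lesssim_j|x|^{-2-j}\quad\text{for }|x|\ge R.
\]

If $\delta<0$, take $R=1/\eta$. The orthogonality conditions hold exactly, and
\[
\|(u,v)\|_{\dot H^{1-2\ep}}\lesssim\eta^{2-2\ep},\qquad\|u\|_{r'}\lesssim\eta^{2\ep}.
\]
Since $\Theta=\eta[y]$ and $|\nabla\Theta|\lesssim\eta|y|\lesssim1$ on $B_{2R}$, we also have $\|w\|_{H^k}\lesssim\eta^{1/2}$. So $\Sigma_R$ is admissible, and we take a neighborhood of it as $\mathcal O$.

If $\delta>0$, let $\mathcal O$ be the set of all admissible data. Let $S_*\in H_Q^\infty$ equal $Q$ outside a compact set; such maps are dense. After a translation, $S_*=Q$ on $B_2$. Define $S_0=\Sigma_R(x/\lambda)$ on $B_1$ and $S_0=S_*$ elsewhere. Fix $R$ and let $\lambda\to0$. The part of $(p,q)$ supported outside $B_1$ is bounded in $H^k$, so after rescaling it is $O(\lambda^{\ep/2})$ in $\dot H^{\ep/2}\cap\dot H^k$. The rescaled inner part converges in $H^k$ to the fields of $\Sigma_R$. For large $R$ and then small $\lambda$, a small adjustment of the parameters gives \eqref{dec} and \eqref{adm}. Finally, $\deg S_0=\deg S_*+1$, and $S_0\to S_*$ in $H^\varsigma$ for $\varsigma<1$. The energy of $S_0$ is that of $S_*$ plus $8\pi+O(R^{-2})$. This proves the remaining claims in (a).
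\end{proof}

\section{Preliminaries}

\subsection{Local theory}
We recall the classical energy method (see \cite{DW,KN}), since we need it for maps of arbitrary degree.

\begin{lemma}\label{lwp}
Each $S_0\in H_Q^\infty$ has a unique maximal solution $S\in C([0,T);H^\infty_Q)$. If $T<\infty$, then $\int_0^T(\|\nabla S\|_\infty^2+\|\nabla^2\phi\|_\infty)dt=\infty$. If $S_0-Q$ is Schwartz, then $p$ and $q$ are continuous with values in the Schwartz class.
\end{lemma}

\begin{proof}
Add $\nu(\Delta S+|\nabla S|^2S)$ to \eqref{ish}, with $0<\nu\le1$. This parabolic system has local smooth solutions. Commuting covariant derivatives shows that
\[
\big(D_t-\kappa b_lD_l-(\nu+i)D_1^2-(\nu-i)D_2^2\big)D_x^j\psi
\]
is a sum of terms $D_x^{j_1}\psi\,D_x^{j_2}\psi\,D_x^{j_3}\psi$ with $j_1+j_2+j_3=j$, and $\nabla^{j_1+1}b\,D_x^{j_2}\psi$ with $j_1+j_2=j$. We use the covariant Gagliardo--Nirenberg inequalities and $\|\nabla^{j+1}b\|_2\lesssim\|\nabla^j\omega\|_2$. They give, uniformly in $\nu$,
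\[
\frac d{dt}\|D_x^j\psi\|_2^2\lesssim_j\big(\|\nabla S\|_\infty^2+\|\nabla^2\phi\|_\infty\big)\|D_x^j\psi\|_2^2 .
\]
The coefficient is controlled by the norms with $j\le2$. Existence follows by compactness, and the same inequality with $\nu=0$ gives the continuation criterion.

For uniqueness, estimate the difference $Z=S-S'$ of two solutions in $H^1$. We have $\|\nabla(\phi-\phi')\|_{L^4\cap\dot H^1}\lesssim\|Z\|_{H^1}$. The only terms that could lose a derivative have the form $\int\nabla Z\cdot(\nabla S\times\nabla^2Z)$. As $\nabla S\perp S$, such a triple product involves $S\cdot\nabla Z$ or $S\cdot\nabla^2Z$. Since $S\cdot\nabla Z=-Z\cdot\nabla S'$, one integration by parts bounds it by $C\|Z\|_{H^1}^2$.

The last claim follows from weighted energy estimates for \eqref{pq}, regarded as a linear system with smooth bounded coefficients and real drift.
\end{proof}

\subsection{Linear estimates}
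For $v\in L^r$ define $g_v$, up to a constant, by $\nabla g_v=\nabla\Delta^{-1}(2W\Re v)$. The linearizations at $W$ of $\bar Dp$, and of the equation for $p$ with $\delta=0$, are
\[
\mathcal Lv=\pb v+(\pb h_0)v+W\pb g_v=W\pb(v/W+g_v),\qquad\mathcal Hv=i\big(\Box v+2(\Box h_0)v+2W\Box g_v\big).
\]
Put $D_0=\pa-\pa h_0$ and
\[
\Pi U=\tfrac12\Delta U+W(U-y\cdot\nabla U)-W^2\Re U.
\]
Then $\Pi1=-Y_0$, $\Pi y_j=Y_j$ for $j=1,2$, and $\Pi i=Y_3$.

\begin{lemma}\label{inter}
If $\nabla^2U\in L^r$, then $\mathcal L\Pi U=D_0(2\pb^2U)$ and $\mathcal H\Pi U=\Pi(i\Box U)$. In particular $\mathcal LY_j=\mathcal HY_j=0$.
\end{lemma}

\begin{proof}
Hardy's inequality gives $\Pi U\in L^r$. Write $\Pi U=W(f_U-g)$, where
\[
f_U=\frac{\Delta U}{2W}+U-y\cdot\nabla U,\qquad g=W\Re U .
\]
From $\nabla W=-W^2y$ and $\Delta W=2W^2-2W^3$ we get $\Delta g=2W\Re\Pi U$. Since $\nabla g\in L^r$, this means $g=g_{\Pi U}$. Also $W\pb f_U=2\pa\pb^2U-\bar yW\pb^2U$, which is the first identity.

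Let $\mathcal K=y_1\pa_1-y_2\pa_2$ and $L=\Box+2\Box h_0$, so that $L(Wf)=W\Box f-2W^2\mathcal Kf$. Direct differentiation gives
\[
\Box f_U=f_{\Box U}+\mathcal K\Delta U-2\Box U,\qquad\mathcal Kf_U=\frac{\mathcal K\Delta U}{2W}-\frac{|y|^2}2\Box U.
\]
Using $W^2|y|^2=2W-W^2$ and $\Box W=2W^3[y]$, we obtain
\[
L(Wf_U)=Wf_{\Box U}-W^2\Box U,\qquad2W\Box g-L(Wg)=W\Box g+2W^2\mathcal Kg=W^2\Re\Box U.
\]
Hence $\mathcal H\Pi U=iWf_{\Box U}+W^2\Im\Box U=\Pi(i\Box U)$.
\end{proof}

Let $\mathcal M$ be the Fourier multiplier with symbol $\mathfrak m(\xi)=2[\xi]/(\xi_1+i\xi_2)^2$, and let $1/r_*=1/2+\ep$. Define $Z^j\in C_c^\infty$ by $\langle\Pi f,Z_j\rangle=-\Re\int fZ^j$. Then $Z^0$ is real and radial, and $\int Z^0=1$.

\begin{lemma}\label{ell}
Let $u,v\in L^r$ and $f\in L^{r_*}$ satisfy $\mathcal Lv=D_0u+f$, and let $\langle v,Z_j\rangle=0$ for all $j$. Then
\[
\|v\|_r\lesssim\|u\|_r+\|f\|_{r_*},\qquad\langle\mathcal Hv,Z_j\rangle=-\Re\int i(\mathcal Mu)Z^j+O(\|f\|_{r_*}).
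\]
\end{lemma}

\begin{proof}
We first find the kernel of $\mathcal L$ in $L^r$. If $\mathcal Lv=0$, then $v/W+g_v$ is entire. Since $v\in L^r$ and $g_v=o(|y|)$, it equals $c_0+c_1y$. The function $G=\Re v/W$ therefore grows at most linearly and solves $\Delta G+2W^2G=0$. In the angular mode $n\ge0$, the solution that is regular at the origin has radial factor
\[
|y|^n\,\frac{(n+1)+(n-1)|y|^2}{1+|y|^2}.
\]
Only $n=0,1$ are allowed. Thus $G$ is bounded, $c_1=0$, and $v=WG+i(\Im c_0)W$ is a real combination of the $Y_j$.

Next suppose that $u=0$. The operator $\mathcal C$ with kernel
\[
\frac{(1+y\bar y')^2}{\pi(y-y')(1+|y|^2)(1+|y'|^2)}
\]
is a right inverse of $\pb+\pb h_0$. This kernel is bounded by $|y-y'|^{-1}$, so $\mathcal C$ maps $L^{r_*}$ to $L^r$. Hence $v-\mathcal C(f-W\pb g_v)$ lies in the finite dimensional space $\{(c_0+c_1y)W\}$. The map $v\mapsto W\pb g_v$ is compact from $L^r$ to $L^{r_*}$, because $\|\nabla g_v\|_{W^{1,r}}\lesssim\|v\|_r$ and $W\in L^2$. If $\|v\|_r\lesssim\|f\|_{r_*}$ failed, compactness would produce a nonzero element of $\ker\mathcal L$ orthogonal to all $Z_j$. This is impossible.

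In general, solve $2\pb^2U=u$ with $\|\nabla^2U\|_r\lesssim\|u\|_r$, $U(0)=0$ and $\nabla U(0)=0$. Then $\Box U=\mathcal Mu$, and $\|\Pi U\|_r\lesssim\|u\|_r$ by Hardy's inequality. By Lemma \ref{inter} and the previous case,
\[
\Big\|v-\Pi U+\sum_j\langle\Pi U,Z_j\rangle Y_j\Big\|_r\lesssim\|f\|_{r_*}.
\]
Both claims now follow from Lemma \ref{inter}, since $v\mapsto\langle\mathcal Hv,Z_j\rangle$ is bounded on $L^r$.
\end{proof}

\subsection{An oscillatory integral}
Let $F=W^3$, so that $\int F=4\pi$. For $Z\in C_c^\infty$, $\zeta\in\R^2$, and $\mu,\mu'>0$ with $\max(\mu,\mu')=1$, put
\[
K_Z(\tau,\zeta,\mu,\mu')=\frac1{4\pi^2}\int\mathfrak m(\xi)e^{-i\tau[\xi]}\Phi(\xi)\,d\xi,\qquad\Phi(\xi)=e^{i\zeta\cdot\xi}\widehat F(\mu'\xi)\widehat Z(-\mu\xi).
\]
The symbol $\mathfrak m$ vanishes on the null lines $[\xi]=0$. This improves the decay $\tau^{-1}$ of a free wave.

\begin{lemma}\label{osc}
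We have $|K_Z|\lesssim_Z\langle\zeta\rangle^2\langle\tau\rangle^{-3/2}$, and $\Re\int_0^\infty K_{Z^0}(\tau,0,1,1)\,d\tau=2$.
\end{lemma}

\begin{proof}
We have $|\nabla^j\Phi|\lesssim\langle\zeta\rangle^2\langle\xi\rangle^{-5}$ for $j\le2$, which settles $\tau\le1$. Write $\xi=\varrho e^{i\vartheta}$, so that $\mathfrak m=2e^{-2i\vartheta}\cos2\vartheta$. Integration by parts in $\varrho$ gives
\[
4\pi^2K_Z=-\frac i\tau\int_0^{2\pi}e^{-2i\vartheta}\int_0^\infty e^{-i\tau\varrho^2\cos2\vartheta}\pa_\varrho\Phi\,d\varrho\,d\vartheta,
\]
because the boundary term has zero angular mean. The inner integral is $O(\langle\zeta\rangle^2|\tau\cos2\vartheta|^{-1/2})$ by van der Corput's lemma. This proves the bound.

For the second claim, $\Phi$ is real and radial with $\Phi(0)=4\pi$. Therefore
\[
\Re\int_0^{\tau}K_{Z^0}=\frac1{2\pi^2}\int_0^{2\pi}\cos2\vartheta\int_0^\infty\frac{\sin(\tau\varrho^2\cos2\vartheta)}\varrho\,\Phi\,d\varrho\,d\vartheta .
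\]
As $\tau\to\infty$, the inner integral converges boundedly to $\pi^2\operatorname{sgn}\cos2\vartheta$. The limit is $\frac12\int_0^{2\pi}|\cos2\vartheta|\,d\vartheta=2$.
\end{proof}

\section{Estimates for the modulation parameters}\label{secM}

In this section and the next we assume \eqref{B1} and \eqref{B2}. The functions $h,\omega,b$ are expressed in the variable $y$, with their natural scaling. Put $P=W+\tilde v$, $g=h-h_0$ and $V=b\cdot\nabla\Theta$. From \eqref{pq},
\begin{equation}\label{weq}
\pa_sw=i\Box w+\tilde\Gamma w+(G_1,G_2),\qquad\tilde\Gamma=\tilde a\Lambda+\tilde\beta\cdot\nabla-i\tilde\gamma,
\end{equation}
where $\tilde a=a-c$, $\tilde\beta=\beta-cz/\lambda$, $\tilde\gamma=\gamma-\frac14\pa_s(c[z/\lambda])$, and
\begin{align*}
G_1&=2i(\cR|\tilde u|^2)\tilde u+\delta\big((\cT_++iV)\tilde u+i\omega P\big),\\
G_2&=\tilde\Gamma W+2i(\Box h_0)\tilde v+2iP\,\cR(2W\Re\tilde v+|\tilde v|^2)+\delta\big((\cT_-+iV)P-i\omega\tilde u\big).
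\end{align*}
The pair $(u,v)$ solves the same system with all tildes removed and $V=0$.

For $0\le s'<s$, primes denote values at $s'$. Put
\[
\sigma=s-s',\quad\ell=\max(\lambda,\lambda'),\quad\mu=\frac\lambda\ell,\quad\mu'=\frac{\lambda'}\ell,\quad\tau=\frac{t-t'}{\ell^2},\quad\zeta=\frac{z-z'}\ell .
\]
By \eqref{B2}, $|\log(\lambda/\lambda')+2\delta\sigma|\le\eta\sigma/9+\eta^{1/2}$. Hence
\begin{equation}\label{geom}
\mu\mu'\lesssim e^{-\eta\sigma},\qquad\tau\sim\min(\sigma,1/\eta),\qquad|\zeta|\lesssim\tau\sup|\beta|\lesssim\eta^{-\ep}.
\end{equation}
If $\delta<0$, then $|z|/\lambda\lesssim\eta^{-1}\sup|\beta|$. In that case the formula $1/c=(4\eta\lambda^2)^{-1}+\int_0^s(\lambda'/\lambda)^2ds'$ gives $|c-4\eta|\le\eta/4$. So for either sign of $\delta$,
\begin{equation}\label{contract}
-3\eta\sigma-1\le\int_{s'}^s\tilde a\le-\eta\sigma+1,\qquad|\tilde a|+|\tilde\beta|+|\tilde\gamma|\lesssim\eta^{1-\ep}.
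\end{equation}

Let $1/m_0=1/2-\ep/4$ and $1/m_1=1/2-3\ep/4$, so that $1/m_0+1/m_1=1/r'$. We use the norm $\|f\|_\cA=\|f\|_\infty+\|\nabla f\|_{H^{k-1}}$ and Moser's product estimate
\[
\|ff'\|_\cA\lesssim\|f\|_\infty\|f'\|_\cA+\|f\|_\cA\|f'\|_\infty .
\]

\begin{lemma}\label{static}
For $m_0\le m\le\infty$,
\begin{gather}
\|w\|_{W^{2,m}}+\|v\|_m\lesssim\eta^{0.98-1/m},\quad\|\nabla w\|_2\lesssim\eta^{0.48},\quad\|\nabla^{k-1}w\|_2\lesssim\eta^{-0.1+\ep/2},\label{s1}\\
\|\nabla g\|_{W^{3,4}}\lesssim\eta^{0.98},\quad\|\nabla h\|_{W^{1,m_1}\cap W^{1,\infty}}\lesssim1,\quad\|V\|_{L^{m_1}\cap L^\infty}\lesssim\eta^{0.48},\label{s2}\\
\|(w,\nabla g,\nabla^2g,V)\|_\cA\lesssim\eta^{-0.1},\qquad\|(|\tilde u|^2,|\tilde v|^2)\|_{H^k}\lesssim\eta^{0.88}.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds for $w$ follow from \eqref{B1}, the embedding $\dot H^{\ep/2}\subset L^{m_0}$, and interpolation. Since $|\Theta|\lesssim\eta|y|^2+\eta^{1-\ep}|y|$,
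\begin{equation}\label{vv}
\|v-e^{i\Theta}\tilde v\|_m=\|(e^{i\Theta}-1)W\|_m\lesssim\eta^{1-\ep-1/m}.
\end{equation}
This gives \eqref{s1}. The remaining bounds, except those for $V$, follow from $\Delta g=2W\Re\tilde v+|\tilde v|^2-|\tilde u|^2$ and the Hardy--Littlewood--Sobolev, Calder\'on--Zygmund and Moser inequalities.

Although $\nabla\Theta$ grows linearly, $V$ has two cancellations. First, the Hessian of $\Theta$ is a multiple of $\operatorname{diag}(1,-1)$, so the kernel of $\nabla\Delta^{-1}$ gives
\[
V=2\pa_2\Delta^{-1}(\omega\,\pa_1\Theta)+2\pa_1\Delta^{-1}(\omega\,\pa_2\Theta).
\]
Second, $\omega\,\pb\Theta=\bar PJ+\tilde u\bar J$, where $J=P\,\pb\Theta-\tilde u\,\pa\Theta$. The constraint in \eqref{constr} says that
\[
J=i(\bar DP-D\tilde u)=i(\pb\tilde v-\pa\tilde u+\tilde v\,\pb h+\tilde u\,\pa h+W\pb g).
\]
Hence $\|J\|_{L^{m_0}\cap L^\infty}\lesssim\eta^{0.48}$ and $\|J\|_{H^{k-1}}\lesssim\eta^{-0.1}$. Thus $\omega\nabla\Theta$ is $O(\eta^{0.48})$ in $L^{m_0/2}\cap L^\infty$ and $O(\eta^{-0.1})$ in $H^{k-1}$. The bounds for $V$ follow.
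\end{proof}

\begin{lemma}\label{source}
We have $\|e^{i\Theta}G_1-i\delta F\|_{r'}\lesssim\eta^{1.4}$ and $\|G_2\|_{r'}\lesssim\eta^{1-\ep}+\|\tilde v\|_r$. Moreover $\mathcal Lv=D_0u+f$ with $\|f\|_{r_*}\lesssim\eta^{1.2}$.
\end{lemma}

\begin{proof}
The coefficients of $\cT_\pm+iV$ are bounded in $L^{m_1}$. So these operators map $W^{1,m_0}$ to $L^{r'}$, and $\|w\|_{W^{1,m_0}}\lesssim\eta^{0.48}$. Next,
\[
\|e^{i\Theta}\omega P-F\|_{r'}\lesssim\|(W+|u|+|v|)^2\|_{m_1}\|(u,v)\|_{m_0}\lesssim\eta^{0.48}.
\]
The terms $\tilde u\,\cR|\tilde u|^2$ and $P\,\cR|\tilde v|^2$ are bounded in $L^{r'}$ by $C\|w\|_{2m_1}^2\lesssim\eta^{1.46}$. Similarly $\|\tilde v\,\cR(W\Re\tilde v)\|_{r'}\lesssim\|\tilde v\|_{m_0}\|\tilde v\|_\infty\lesssim\eta^{1.46}$. The two linear terms $(\Box h_0)\tilde v$ and $W\cR(W\Re\tilde v)$ are $O(\|\tilde v\|_r)$, since $|\Box h_0|\lesssim W\in L^m$ for all $m>1$. Together with \eqref{contract}, this proves the first two bounds.

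The constraint in \eqref{constr} gives
\[
f=-W\pb\Delta^{-1}(|v|^2-|u|^2)-v\,\pb g-u\,\pa g .
\]
We place the gradient factors in $L^4$. Then $\|f\|_{r_*}\lesssim\|(u,v)\|_{8/3}^2+\eta^{0.7}\|\nabla g\|_4\lesssim\eta^{1.2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propM}]
\textbf{(a) The modulation equations.} Pair the equation for $v$ with $Z_j$, and put $(a_0,\dots,a_3)=(a,\beta_1,\beta_2,-\gamma)$. The terms nonlinear in $v$ are estimated as in Lemma \ref{source}, so
\begin{equation}\label{mod}
a_j=-\langle\mathcal Hv,Z_j\rangle-\delta\langle\cT^0_-W,Z_j\rangle+O\Big(\eta^{1.4}+\eta^{0.98}\sum_i|a_i|\Big).
\end{equation}
Here $\cT_-^0$ is $\cT_-$ with $h=h_0$. The real part of $\cT^0_-W$ is odd in $y_1$, so the second term vanishes for $j=0$.

At $s=0$, \eqref{adm} and \eqref{vv} make \eqref{B1} strict. Since $z(0)=0$ and $c(0)\le4\eta$, Lemma \ref{static} and \eqref{mod} hold at $s=0$ without assuming \eqref{B2}. They give $|a_j(0)|\lesssim\|v(0)\|_r+\eta\lesssim\eta$. So \eqref{B2} is strict as well.

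\textbf{(b) The $L^r$ bound.} The free flow in the rescaled variables is
\[
\cU(s,s')f(y)=e^{i(\alpha'-\alpha)}\frac\lambda{\lambda'}\Big(e^{i(t-t')\Box}f\Big(\frac{\cdot-z'}{\lambda'}\Big)\Big)(z+\lambda y).
\]
The kernel of $e^{it\Box}$ is $(4\pi|t|)^{-1}e^{i[x]/4t}$. Hence $\|\cU(s,s')\|_{L^{r'}\to L^r}\lesssim(\mu\mu'/\tau)^{1-2\ep}$. By \eqref{geom}, the integral of this norm in $s'$ is $O(\eta^{-2\ep})$. Also
\[
\|\cU(s,0)u(0)\|_r\lesssim\lambda^{1-2\ep}\min\big(\eta^{1.9},\,t^{-1+2\ep}\|u(0)\|_{r'}\big)\lesssim\eta^{1.4},
\]
because $\lambda\lesssim1$ if $\delta>0$, and $\lambda^2\sim1+\eta t$ if $\delta<0$. The source in the equation for $u$ is $e^{i\Theta}G_1$. So Lemma \ref{source} gives
\begin{equation}\label{duh}
u(s)=i\delta\int_0^s\cU(s,s')F\,ds'+O_{L^r}(\eta^{1.3}),\qquad\|u\|_r\lesssim\eta^{1-2\ep}.
\end{equation}
Lemma \ref{ell} and \eqref{vv} give the same bound for $\|v\|_r$ and $\|\tilde v\|_r$.

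\textbf{(c) The law for the scale.} By Lemma \ref{ell} and \eqref{duh},
\begin{equation}\label{law}
\langle\mathcal Hv,Z_j\rangle=\delta\Re\int_0^se^{i(\alpha'-\alpha)}\mu\mu'K_{Z^j}(\tau,\zeta,\mu,\mu')\,ds'+O(\eta^{1.2}).
\end{equation}
By Lemma \ref{osc} and \eqref{geom}, the range $\sigma\ge\eta^{-1/4}$ contributes $O(\eta^{1/8-2\ep})$ to the integral. For $\sigma\le\eta^{-1/4}$, \eqref{B2} gives
\[
|\alpha-\alpha'|+|\zeta|+|\mu-1|+|\mu'-1|+|\tau-\sigma|\lesssim\eta^{1/2-\ep}.
\]
Since $K_{Z^j}$ is uniformly Lipschitz in this range, the integrand equals $K_{Z^j}(\sigma,0,1,1)+O(\eta^{1/2-\ep})$. So the integral in \eqref{law} is bounded for every $j$. For $j=0$ its real part is $2+O(\eta^{0.1}+\langle s\rangle^{-1/2})$, by Lemma \ref{osc}. Inserting this in \eqref{mod} completes the proof of \eqref{impM}.

\textbf{(d) The energy.} By \eqref{pq}, \eqref{duh} and the proof of Lemma \ref{source},
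\[
\frac{dE}{ds}=8\delta\langle u,i\omega(W+v)\rangle=8\delta^2\int_0^s\langle\cU(s,s')F,F\rangle\,ds'+O(\eta^{2.3}).
\]
The explicit kernel gives
\[
\int(\cU F)F=\frac{e^{i(\alpha'-\alpha)}\mu\mu'}{4\pi\tau}\iint e^{i[\zeta+\mu y-\mu'y']/4\tau}F(y)F(y')\,dy\,dy'.
\]
By \eqref{impM}, this equals $\frac{4\pi}\sigma(1+O(\eta\sigma+1/\sigma))$ for $1\le\sigma\le1/\eta$. It is $O(\eta e^{-\eta\sigma})$ for $\sigma\ge1/\eta$, and it is $O(1)$ for $\sigma\le1$ by unitarity. Integration gives \eqref{dE}.
\end{proof}

\section{Estimates for the radiation}\label{secR}

By \eqref{impM} and Lemma \ref{source}, we now know that $G=(G_1,G_2)$ satisfies
\begin{equation}\label{now}
\|G\|_{r'}\lesssim\eta^{1-2\ep},\qquad\text{and that}\qquad|\tilde a|+|\tilde\beta|\lesssim\eta .
\end{equation}
The dilation in \eqref{weq} damps every norm of positive order. At top order this damping does not dominate the terms supported near the bubble. We absorb those terms by a local smoothing correction to the energy, in the spirit of Doi \cite{Doi}. Let $\rho=\langle y\rangle^{-3/4}$ and $\cS_l=\|\rho w\|_{H^l}$.

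\begin{lemma}\label{top}
For $j=1,2$ we can write
\[
\pa_j^{k-1}G=R_{k-1}+R'_{k-1},\qquad\pa_j^kG=\delta b\cdot\nabla\pa_j^kw+R_k+R_k',
\]
with $\|\rho^{-1}R_l\|_2\lesssim\cS_l+\eta^{0.8}$ and $\|R'_l\|_2\lesssim\eta^{1.3}$.
\end{lemma}

\begin{proof}
We start with the terms that carry no factor $\delta$. We have $\rho^{-1}W\in H^\infty$ and $\rho^{-1}W\lesssim\rho$. So $\tilde\Gamma W$, $(\Box h_0)\tilde v$ and $W\cR|\tilde v|^2$ go into $R_l$, by \eqref{contract} and \eqref{s3}.

Let $f=\cR(W\Re\tilde v)$. The operator $\cR$ is bounded on $L^2$ with the $A_2$ weight $\rho^{-2}$, so $\|\rho^{-1}f\|_{H^l}\lesssim\|\rho^{-1}W\tilde v\|_{H^l}$. This is $O(\cS_l)$, and for $l=2$ it is $O(\eta^{0.98})$ by \eqref{s1}. Therefore
\[
\|\rho^{-1}fP\|_{H^l}\lesssim\cS_l\|P\|_\infty+\eta^{0.98}\|P\|_\cA\lesssim\cS_l+\eta^{0.88}.
\]
By \eqref{s1}, $\|\cR|\tilde u|^2\|_\infty\lesssim\||\tilde u|^2\|_{W^{1,4}}\lesssim\eta^{1.7}$, and likewise for $\tilde v$. With \eqref{s3}, the two cubic terms are $O(\eta^{1.6})$ in $\cA$. They go into $R_l'$.

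In the terms with a factor $\delta$, expand $h=h_0+g$ and $P=W+\tilde v$. For $l=k$, remove $\delta b\cdot\nabla\pa_j^kw$ and use Moser's commutator estimate on the rest. Consider first a term containing one of $W,\nabla W,\nabla h_0,\nabla^2h_0$. The $n$-th derivative of such a factor is $O(\langle y\rangle^{-1-n})$, which absorbs $\rho^{-1}$. By \eqref{s3}, the term contributes $O(\eta^{0.9})$ to $\|\rho^{-1}R_l\|_2$. Every other term contains at least two factors among $w,\nabla w,\nabla g,\nabla^2g,V$. Each of these is $O(\eta^{0.48})$ in $L^\infty$, so the term contributes $O(\eta^{1+0.48-0.1})$ to $\|R_l'\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propR}]
\textbf{(a) The low norm.} Let $\tilde\cU(s,s')$ be the propagator of $i\Box+\tilde\Gamma$. It multiplies the $\dot H^\varsigma$ norm by $\exp(\varsigma\int_{s'}^s\tilde a)$. By \eqref{contract}, its norm from $L^{r'}$ to $L^r$ is $O(|s-s'|^{-1+2\ep})$ for $|s-s'|\le1/\eta$. For an interval $[s_1,s_2]$ of length at most $1/\eta$, put $I=w(s_2)-\tilde\cU(s_2,s_1)w(s_1)$. Duhamel's formula, the $TT^*$ argument and \eqref{now} give
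\[
\|I\|_2^2\lesssim\eta^{2-4\ep}\iint_{[s_1,s_2]^2}|s-s'|^{-1+2\ep}\,ds\,ds'\lesssim\eta^{1-6\ep}.
\]
Also $\|I\|_{\dot H^1}\lesssim1$ by \eqref{s1}. Hence $\|I\|_{\dot H^{\ep/2}}\lesssim\eta^{1/2-4\ep}$. Divide $[0,s]$ into such intervals. By \eqref{contract} and \eqref{adm},
\[
\|w(s)\|_{\dot H^{\ep/2}}\lesssim\eta^{0.495}+\eta^{1/2-4\ep}\sum_{n\ge0}e^{-\ep n/2}\lesssim\eta^{0.495}.
\]

\textbf{(b) The high norm.} The identities below involve the unbounded field $y\cdot\nabla$. They are justified by differentiating in the original variables. Let $H^2=\sum_j\|\pa_j^kw\|_2^2$. Since $|\operatorname{div}b|\lesssim\rho^2+\eta^{0.98}$, Lemma \ref{top} gives
\begin{equation}\label{en}
\frac d{ds}H^2\le2k\tilde aH^2+C(\cS_k^2+\eta).
\end{equation}
Let $\varphi(x)=\int_0^x\langle x'\rangle^{-3/2}dx'$ and
\[
\mathcal P=\sum_{j=1,2}(-1)^{j-1}\Im\int\varphi(y_j)\,\overline{\pa_j^{k-1}w}\cdot\pa_j^kw .
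\]
By \eqref{s1}, $|\mathcal P|\lesssim\eta^{-0.2+\ep/2}$. The functions $\varphi$, $\varphi'$ and $x\varphi'$ are bounded, so by \eqref{now} the operator $\tilde\Gamma$ contributes $O(\eta^{0.8+\ep/2})$ to $d\mathcal P/ds$. With Lemma \ref{top} we obtain
\[
\frac{d\mathcal P}{ds}=\sum_j\int\Big(2\varphi'(y_j)|\pa_j^kw|^2-\frac12\varphi'''(y_j)|\pa_j^{k-1}w|^2\Big)+O\big((\cS_{k-1}+\eta^{0.8})\cS_k+\eta^{0.8+\ep/2}\big).
\]
We have $|\varphi'''|\lesssim\varphi'$ and $\rho^2\le\varphi'(y_j)$. For any $\theta>0$, interpolation in one and in two dimensions gives
\begin{gather*}
\int\varphi'(y_j)|\pa_j^{k-1}w|^2\le\theta\int\varphi'(y_j)|\pa_j^kw|^2+C_\theta\|\nabla w\|_2^2,\\
\cS_{k-1}\le\theta\cS_k+C_\theta\cS_0,\qquad\cS_k\lesssim\sum_j\|\rho\,\pa_j^kw\|_2+\cS_0 .
\end{gather*}
By \eqref{s1}, $\|\nabla w\|_2+\cS_0\lesssim\eta^{0.48}$. Hence, for some $c_0>0$,
\[
\frac{d\mathcal P}{ds}\ge c_0\cS_k^2-C\eta^{0.8+\ep/2}.
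\]
Combine this with \eqref{en}. For a large constant $C_1$, the function $\mathcal E=H^2-C_1\mathcal P$ satisfies
\[
\frac{d\mathcal E}{ds}\le2k\tilde a\,\mathcal E+C\eta^{0.8+\ep/2}.
\]
Gronwall's inequality, \eqref{contract} and \eqref{adm} give $\mathcal E\le C\eta^{-0.2+\ep/2}$. The same bound follows for $H^2$, and $H\sim\|w\|_{\dot H^k}$.
\end{proof}

\section{Estimates for the topological charge}\label{secB}

In this section constants may depend on $\kappa$, and $E\ge8\pi$ and $M$ are as in Theorem \ref{thmB}. We use moments of $\omega$, as Papanicolaou and Tomaras \cite{PT} did for the elliptic ferromagnet. For $\chi\in C_c^\infty$ put $X=(\pa_2\chi,\pa_1\chi)$. Testing \eqref{charge} and symmetrizing the last term gives
\begin{equation}\label{vir}
\begin{aligned}
\frac d{dt}\int\chi\omega={}&\int\big(\pa_1\pa_2\chi\,|\nabla S|^2-\Delta\chi\,\pa_1S\cdot\pa_2S\big)\\
&-\frac\kappa{2\pi}\iint\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}\,\omega(x)\omega(x')\,dx\,dx'.
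\end{aligned}
\end{equation}
The right side is $O(E^2\|\nabla^2\chi\|_\infty)$. For $\chi=x_1x_2$ it is formally $E(t)-8\pi\kappa(\deg S)^2$. We will localize this identity around one charged region.

For a finite signed measure $\nu$, let $\|\nu\|_*$ be the supremum of $\int\chi\,d\nu$ over bounded $1$-Lipschitz functions $\chi$. A \emph{configuration} is a measure $4\pi\sum_{i=1}^nd_i\delta_{z_i}$ with distinct points $z_i$, nonzero integers $d_i$, and $\sum|d_i|\le E$. The next lemma is a quantitative form of the familiar quantization of charge; compare \cite{BCK}.

\begin{lemma}\label{quant}
At each time there is a configuration $\nu$ with $\|\omega-\nu\|_*\le\ell_0:=C\sqrt{ME}$.
\end{lemma}

\begin{proof}
Let $P\in\mathbb S^2$ with $P\cdot Q<0$. In polar coordinates centered at $-P$, the form $(1-\cos\vartheta)d\varphi$ is a primitive of the area form away from $P$. Subtracting the differential of a linear function, we get a primitive $\alpha_P$ with $|\alpha_P(S)|\le C|S-Q|/|S-P|$. If $P$ is a regular value of $S$, Stokes' theorem gives
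\[
\int\chi\omega=4\pi\sum_{S(x)=P}\operatorname{sgn}\omega(x)\,\chi(x)-\int d\chi\wedge S^*\alpha_P .
\]
Average over the hemisphere. The mean of $\|S^*\alpha_P\|_1$ is at most $C\int|S-Q||\nabla S|\le C\sqrt{ME}$. By the area formula, the mean of $\#S^{-1}(P)$ is at most $E/4\pi$. Choose a regular value at which each quantity is at most three times its mean.
\end{proof}

Let $N=\lfloor E\rfloor$, and let $L\ge E^{100}$ be larger than a constant depending on $\kappa$.

\begin{lemma}\label{pin}
Suppose that $T\ge2\ell_0^2L^{2N}$. Then, after a translation, there are $\varrho>0$, an integer $d\neq0$ and an interval $I\subset[0,T]$ of length $L^{0.9}\varrho^2$ with the following property. For each $t\in I$ there is a configuration $\nu(t)$ with $\|\omega(t)-\nu(t)\|_*\le\varrho$ which has exactly one atom in $B(0,L^{0.9}\varrho)$. This atom has weight $4\pi d$ and lies in $B(0,CE^2\varrho)$.
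\end{lemma}

\begin{proof}
For $\varrho\ge\ell_0$, let $n(t,\varrho)$ be the least number of atoms of a configuration within distance $\varrho$ of $\omega(t)$. Lemma \ref{quant} and $\deg S\ne0$ give $1\le n(t,\varrho)\le N$. For $0\le j\le N$ put
\[
\varrho_j=\ell_0L^{N-j},\qquad T_j=\sum_{i<j}\varrho_i^2\le T,\qquad n_j=\max_{0\le t\le T_j}n(t,\varrho_j).
\]
The sequence $n_j$ is nondecreasing, so $n_j=n_{j+1}=:n$ for some $j<N$. Choose $t_0\le T_j$ with $n(t_0,\varrho_j)=n$. Set $\varrho=\varrho_{j+1}$, $R=L^{0.9}\varrho$ and $I=[t_0,t_0+\varrho R]\subset[0,T_{j+1}]$. For $t\in I$ choose $\nu(t)$ with at most $n$ atoms and $\|\omega(t)-\nu(t)\|_*\le\varrho$.

The configuration $\nu(t_0)$ has exactly $n$ atoms $z_1,\dots,z_n$. They are at least $4R$ apart. Otherwise, merging two of them would give $n(t_0,\varrho_j)<n$, because $\varrho+16\pi ER\le L\varrho$. By \eqref{vir}, for $t\in I$,
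\[
\Big|\int\chi\,d(\nu(t)-\nu(t_0))\Big|\le2\varrho\|\nabla\chi\|_\infty+CE^2\varrho R\|\nabla^2\chi\|_\infty .
\]
For a bump function at scale $R$, the right side is less than $1$. So $\nu(t)$ has an atom in each ball $B(z_i,R)$. Since it has at most $n$ atoms, it has exactly one in each ball and no others. Translate so that $z_1=0$. A bump equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$ shows that the weight of the first atom is constant. Multiplying this bump by $x_1$ or $x_2$ shows that the atom stays within $CE^2\varrho$ of the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $T\ge2\ell_0^2L^{2N}$ and apply Lemma \ref{pin}. Let $\theta(r)$ be a smooth nonincreasing function, equal to $1$ for $r\le L^{1/3}\varrho$ and to $0$ for $r\ge L^{2/3}\varrho$, with $|r\theta'|+|r^2\theta''|\le C/\log L$. We use \eqref{vir} with $\chi=x_1x_2\theta(|x|)$. On $I$,
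\[
\Big|\int\chi\omega\Big|\le C(L^{2/3}+E^5)\varrho^2\le CL^{-1/5}|I|.
\]
So the mean over $I$ of the right side of \eqref{vir} is $O(L^{-1/5})$.

We have $\pa_1\pa_2\chi=\theta+O(1/\log L)$ and $\pa_j^2\chi=O(1/\log L)$. Hence the kernel in \eqref{vir} equals
\[
\int_0^1\theta(|x'+\tau(x-x')|)\,d\tau+O(1/\log L)=\theta\big(\max(|x|,|x'|)\big)+O(1/\log L).
\]
Here we used that $\int_0^1\big|\log\frac{|x'+\tau(x-x')|}{\max(|x|,|x'|)}\big|d\tau\le C$. Let $m(r)=\int_{B_r}\omega$, so that $|m|\le E$. Radial test functions give
\[
\int_{L^{1/3}\varrho}^{L^{2/3}\varrho}|m(r)-4\pi d|\,dr\le\varrho .
\]
Therefore
\[
\iint\theta\big(\max(|x|,|x'|)\big)\omega(x)\omega(x')=-\int_0^\infty\theta'm^2\,dr=16\pi^2d^2+O(EL^{-1/3}).
\]
Let $\bar E$ be the mean over $I$ of $\int\theta|\nabla S|^2$. We have shown that
\[
|\bar E-8\pi\kappa d^2|\le CE^2/\log L .
\]
On the other hand, $|\nabla S|^2\ge2|\omega|$ gives $8\pi|d|-CL^{-1/3}\le\bar E\le E$. Thus
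\begin{equation}\label{last}
8\pi|d|-\frac{CE^2}{\log L}\le8\pi\kappa d^2\le E+\frac{CE^2}{\log L}.
\end{equation}

If $\kappa\le0$, this is impossible when $\log L=C'E^2$ with $C'$ large. Hence $T<2\ell_0^2L^{2N}\le M\exp(C_\kappa E^3)$, which is (a).

If $\kappa>0$ and $L$ is large in terms of $\kappa$ and $E$, the first inequality in \eqref{last} forces $|d|\ge\lceil1/\kappa\rceil$. The second then contradicts $E<8\pi\kappa\lceil1/\kappa\rceil^2$. This proves (b).

The growth statement follows from (a). For $\kappa=0$,
\[
\pa_t|S-Q|^2=-2Q\cdot\big(\pa_1((S-Q)\times\pa_1S)-\pa_2((S-Q)\times\pa_2S)\big).
\]
So $\|S-Q\|_2$ is conserved, and it is the energy that grows.
\end{proof}

\end{document}
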